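# The four-strand braid group and Aut(F₂) are linear over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real $q\in(0,1)$ and every sufficiently small real $t>0$, the Lawrence–Krammer representation of $B_4$ is faithful and discrete. Modulo the centre it is a quasi-isometric embedding that preserves a properly convex cone. The parameters may be rational numbers or algebraic units. Consequently $B_4$ embeds in $GL_{12}(\mathbb Z)$, and $\mathrm{Aut}(F_2)$ embeds in $GL_{24}(\mathbb Z)$.

## 1. Introduction

Krammer [K1] proved that the Lawrence–Krammer representation of $B_4$ over $\mathbb Z[q^{\pm1},t^{\pm1}]$ is faithful. Bigelow [Bi] and Krammer [K2] then proved this for all $B_n$. The argument in [K2] allows any real $q\in(0,1)$, but $t$ must be transcendental. Bharathram, Birman and Brendle [BBB] have recently announced that the Burau representation of $B_4$ is faithful, again over a Laurent polynomial ring.

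Much is known about the images of numerical specializations. Stoimenow [St] proved density in the unitary group for many parameters of modulus one, but needs algebraic independence whenever he uses faithfulness. Scherich [Sc] used Salem numbers to construct specializations of Jones and BMW representations with discrete image. Neither method controls the kernel.

These results leave open whether braid groups are linear over $\mathbb Z$, or even over $\mathbb Q$. They also leave open whether braid groups have discrete faithful linear representations, a question already called long-standing in [R]. To my knowledge, none of these questions had been answered for any $n\ge4$, or for $\mathrm{Aut}(F_2)$. We answer them for $n=4$.

Let $\rho=\rho_{q,t}:B_4\to GL_6(\mathbb R)$ be the Lawrence–Krammer representation, with Krammer's sign for $t$. Let $\ell(g)$ be the exponent sum of a braid, let $\Delta$ be the half twist, and put
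$$\tau=(tq^4)^{1/6},\qquad \rho_0(g)=\tau^{-\ell(g)}\rho(g).$$

**Theorem.** *For every $q\in(0,1)$ there is $t_0>0$ such that the following hold for **every** $t\in(0,t_0)$.*

1. *$\rho$ is faithful and has discrete image.*
2. *$\rho_0$ induces an injective quasi-isometric embedding $B_4/\langle\Delta^2\rangle\to SL_6(\mathbb R)$.*
3. *$\rho$ preserves a properly convex cone with nonempty interior.*

**Corollary.**

1. *$B_4$ embeds in $GL_6(\mathbb Z[\frac12])$ and in $GL_{12}(\mathbb Z)$.*
2. *$\mathrm{Aut}(F_2)$ embeds in $GL_{24}(\mathbb Z)$. The mapping class groups of the five-punctured sphere and the twice-punctured torus are linear over $\mathbb Z$.*
3. *The pairs of algebraic numbers $(q,t)$ at which $\rho$ is faithful are dense in the torus $|q|=|t|=1$.*

I do not prove the corresponding statements for $n\ge5$. The finite calculation in Lemma 3 is special to four strands. The proof also does not give an explicit $t_0$.

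**Method.** We start from Krammer's idea [K2] that at $t=0$ the matrices are nonnegative and do not vanish along Garside normal forms. For fixed real $t$, the errors in this approximation accumulate along long words. We therefore apply it only to words made of boundedly many powers of generators, and use it to show that a certain invariant system of inequalities is locally convex (§§3–4). A local-to-global argument in the tradition of Tietze–Nakajima, Koszul and Vinberg then handles all braids (§5).

## 2. The representation and its limit at $t=0$

Fix $q\in(0,1)$ and put $\varepsilon=1-q$. All constants may depend on $q$.

Take Krammer's basis $x_{ij}$ from [K2], multiply $x_{ij}$ by $q^i$, and call the vectors with indices $12,23,34,13,24,14$ respectively $a,b,c,u,v,w$. They span $V=\mathbb R^6$, and the generators act as follows.

| | $\sigma_1$ | $\sigma_2$ | $\sigma_3$ |
|---|---|---|---|
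| $a$ | $tq^2a$ | $qu+\varepsilon a$ | $a$ |
| $b$ | $qu+\varepsilon b$ | $tq^2b$ | $qv+\varepsilon b$ |
| $c$ | $c$ | $qv+\varepsilon c$ | $tq^2c$ |
| $u$ | $b-tq\varepsilon a$ | $a-tq\varepsilon b$ | $qw+\varepsilon u$ |
| $v$ | $qw+\varepsilon v$ | $c-tq\varepsilon b$ | $b-tq\varepsilon c$ |
| $w$ | $v-tq\varepsilon a$ | $w+t\varepsilon^2b$ | $u-tq\varepsilon c$ |

Write $e_1=a$, $e_2=b$, $e_3=c$ and $e=a+b+c$. Let $J$ exchange $a\leftrightarrow c$ and $u\leftrightarrow v$ and fix $b,w$. We use maximum norms in this basis.

For a positive braid $g$, let $A(g)$ be the value of $\rho(g)$ at $t=0$, and let $A_k=A(\sigma_k)$. A *syllable* is a positive power of one generator. A positive braid *has at most $N$ syllables* if it is a product of at most $N$ of them.

**Lemma 1.**

(a) *$J\rho(\sigma_k)J=\rho(\sigma_{4-k})$, $\det\rho(\sigma_k)=\tau^6$, and $\rho(\Delta)=\tau^6J$.*

(b) *$\rho(\sigma_1\sigma_2\sigma_3)$ sends $(u,a,b)$ to $q(v,b,c)$, and $A(\sigma_1\sigma_2\sigma_3)$ kills $c,v,w$.*

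(c) *If $y$ has zero $e_k$-coordinate, then $A_k^my=(1-p_m)y+p_mA_ky$. Here $p_0=0$, $p_1=1$, and $\varepsilon\le p_m\le1-q\varepsilon$ for $m\geq2$.*

(d) *If $g$ has at most $N$ syllables, then $\rho(g)=A(g)+O_N(t)$. Moreover, $A(g)$ is a convex combination of matrices $A(f)$ with $\ell(f)\le2N$, in which each nonzero coefficient is at least $(q\varepsilon)^N$.*

*Proof.* Parts (a) and (b) follow from the table. For (c), the table gives $A_k^2y=\varepsilon A_ky+qy$, so $p_{m+1}=1-qp_m$.

Vectors in the image of $A_k$ have zero $e_k$-coordinate. Hence $A_k^m=(1-p_{m-1})A_k+p_{m-1}A_k^2$ for $m\ge1$, which gives the second assertion of (d). Finally, $\rho(\sigma_k)-A_k$ has image $\mathbb Re_k$, so
$$\rho(\sigma_k)^m-A_k^m=\sum_{j<m}(tq^2)^j(\rho(\sigma_k)-A_k)A_k^{m-1-j}=O(t)$$
uniformly in $m$. ∎

### Garside theory

We use the following standard facts [EM]. The positive monoid is cancellative and has least common multiples. The divisors of $\Delta$ are called *simple*. They are the positive braids in which any two strands cross at most once.

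Let $L(s)$ and $R(s)$ be the sets of $k$ such that $\sigma_k$ divides $s$ on the left and on the right, respectively. If $s$ is simple and $k\notin L(s)$, then $\sigma_ks$ is simple. Every positive braid has a normal form
$$s_1\cdots s_m\Delta^j,\qquad s_i\ne1,\Delta\text{ simple},\quad L(s_{i+1})\subset R(s_i).$$
By Lemma 1(a), $\rho(s)^{-1}=O(1/t)$ for simple $s$.

**Lemma 2.** *If $g$ has at most $N$ syllables and the simple braid $s$ divides $g$ on the left, then $s^{-1}g$ has at most $11N$ syllables.*

*Proof.* Write $g=\sigma_k^mg'$, and write the least common right multiple of $s$ and $\sigma_k^m$ as $sf=\sigma_k^ms'$. Then $s'$ divides $g'$, and $s^{-1}g=f\,s'^{-1}g'$. Since $\sigma_k^m\Delta$ is a common multiple, $s'$ is simple.

In $\sigma_k^ms'$, and hence in $f$, five of the six pairs of strands cross at most once. Consecutive crossings of the sixth pair use the same generator. Thus $f$ has at most 11 syllables. Now use induction on $N$. ∎

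### Twelve triples

Let $\mathcal P$ be the convex cone generated by
$$a,\ b,\ c,\ u,\ v,\quad qw+\varepsilon u,\quad qw+\varepsilon v,\quad qw+\varepsilon a,\quad qw+\varepsilon c.$$
It is invariant under $J$ and the $A_k$. Up to symmetry, the only case needing rearrangement is
$$A_2(qw+\varepsilon a)=q(qw+\varepsilon u)+\varepsilon(qw+\varepsilon a).$$
Let $\mathcal A\subset\mathcal P$ be the convex cone generated by all vectors $A(g)e_k$. It contains
$$\alpha=qu+\varepsilon a,\qquad \beta=qv+\varepsilon b,\qquad \gamma=A_3\alpha=q(qw+\varepsilon a)+\varepsilon\alpha .$$

Matrices act on triples of vectors entry by entry. Define
$$\begin{aligned}
T_0&=(u,\ a,\ b),& T_3&=(qw+\varepsilon\alpha,\ qa+\varepsilon\alpha,\ q(qv+\varepsilon c)),\\
T_1&=(qw+\varepsilon u,\ a,\ \beta),& T_4&=q(u,a,qb)+\varepsilon(\gamma,\gamma,0),\\
T_2&=(qw+\varepsilon a,\ \alpha,\ qc),& T_5&=A_3T_4 .
\end{aligned}$$
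The *twelve triples* are the $T_i$ and the $JT_i$. All conditions that we impose on triples will be symmetric in the last two entries, so we allow these entries to be interchanged.

Call a triple $(x,y,z)$ *dominated* if $M(y+z)-x\in\mathcal P$ for some $M>0$. Call it an *exit* if, in addition, $x,y,z\in\mathcal A$. Exits form a convex cone invariant under the $A_k$.

**Lemma 3.** *The following table holds.*

| | $A_1$ | $A_2$ | $A_3$ |
|---|---|---|---|
| $T_0$ | exit | exit | $T_1$ |
| $T_1$ | exit | $T_2$ | $qT_0+\varepsilon T_1$ |
| $T_2$ | $qJT_0$ | $T_3$ | exit |
| $T_3$ | $S(1)$ | $qT_2+\varepsilon T_3$ | $T_4$ |
| $T_4$ | exit | exit | $T_5$ |
| $T_5$ | exit | $S'$ | $qT_4+\varepsilon T_5$ |

*Here, for $\varepsilon\le p\le1$,*
$$\begin{aligned}
S(p)&=A_1\big((1-p)T_2+pT_3\big)\\
&=q\big(v+p\varepsilon b,\ (1-pq)b,\ (1-pq)c+pq(qw+\varepsilon v)\big),
\end{aligned}$$
*and*
$$S'=q(qw+\varepsilon a,\ \alpha,\ q^2c)+\varepsilon(\zeta,\zeta,0),\qquad \zeta=\varepsilon\gamma+q^2a+q\varepsilon\alpha .$$
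*The triples $S(p)$ and $S'$ are dominated, uniformly in $p$.*

*Proof.* The identities follow from the action table. The first four exits are
$$\begin{aligned}
A_1T_0&=(b,\,0,\,qu+\varepsilon b),& A_2T_0&=(a,\,\alpha,\,0),\\
A_1T_1&=(\beta,\,0,\,q(qw+\varepsilon u)+\varepsilon\beta),& A_3T_2&=(\alpha,\,\gamma,\,0).
\end{aligned}$$
The triples $T_4,T_5$ are obtained from $T_0,T_1$ by rescaling the entries positively and adding a triple $(y,y,0)$ with $y\in\mathcal A$. This gives the other three exits. To compute $S'$, use $A_3\gamma=\varepsilon\gamma+q\alpha$ and $A_2\gamma=\gamma$.

The triple $S(p)$ is dominated because its last entry equals
$$q(1-p)c+pq\big(q(qw+\varepsilon c)+\varepsilon(qv+\varepsilon c)\big).$$
The triple $S'$ is dominated because $\zeta-q\varepsilon(qw+\varepsilon a)\in\mathcal P$. ∎

Let $G^0\in V^*$ take the value 1 on each basis vector. Fix $M_0\ge1/\varepsilon$ large enough for all the dominations in Lemma 3, and so large that $G^0(M_0(y+z)-x)\ge0$ for each of the twelve triples.

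For $M'\ge M_0$, let $\mathcal Q_{M'}$ be the cone generated by $\mathcal P$ and the twelve vectors $M'(y+z)-x$. By Lemma 3 it is invariant under the $A_k$.

**Lemma 4.** *Let $F\in V^*$ be nonnegative on $\mathcal Q_{M'}$.*

(a) *If $F\ne0$, then $F(e)>0$.*

(b) *If $s$ is simple and $F(e_k)>0$ for some $k\notin L(s)$, then $FA(s)e_l>0$ for some $l\notin R(s)$.*

*Proof.* (a) If $F$ kills $a,b,c$, the inequalities from $T_0$ and $JT_0$ show that it kills $u,v$. Those from $T_1$ then show that it kills $w$.

(b) The braid $s$ is a prefix of $s^*=\sigma_k^{-1}\Delta=\Delta\sigma_{4-k}^{-1}$, and $\rho(s^*)e_{4-k}=q^2e_k$. Hence $FA(s)\neq0$. By (a), $FA(s)e_l>0$ for some $l$. Since $A_le_l=0$, we have $l\notin R(s)$. ∎

## 3. The inequalities

Put $M=2M_0$. Fix $\kappa\in(0,\frac12)$ with $1-q\varepsilon<q^\kappa$. Set
$$\eta=t\log(1/t),\qquad \theta=\sqrt{t\eta},$$
so that $t\ll\theta\ll\eta$ as $t\to0$. For $y,z\ge0$ define
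$$\Psi(y,z)=\eta^\kappa\min\big(y^\kappa z^{1-\kappa},\,y^{1-\kappa}z^\kappa\big)=\eta^\kappa\max(y,z)^\kappa\min(y,z)^{1-\kappa}.$$
This function is increasing, concave and homogeneous of degree one. We extend it to real arguments by taking positive parts.

Write $\tilde y=y+\theta(y+z)$ and $\tilde z=z+\theta(y+z)$. The set
$$\mathcal C=\{(x,y,z)\in\mathbb R^3:\ \tilde y,\tilde z\ge0,\quad -\Psi(\tilde y,\tilde z)\le x\le M(y+z)\}$$
is a closed convex cone.

Let $\mathcal T_N$ be the set of triples $\rho(g)T$ of norm at least $t^N$, where $T\in\{T_0,JT_0\}$ and $g$ has at most $N$ syllables. Call $G\in V^*$ *$N$-admissible* if $G(\mathcal T_N)\subset\mathcal C$. For small $t$ and simple $s$,
$$J\mathcal T_N=\mathcal T_N,\qquad \rho(s)\mathcal T_N\subset\mathcal T_{N+6}.\tag{1}$$

Consider the graph with vertex set $B_4/\langle\Delta\rangle$ in which $g\langle\Delta\rangle$ is adjacent to $gs\langle\Delta\rangle$ for each simple $s\neq 1,\Delta$. This is the 1-skeleton of Bestvina's normal form complex [Be]. It is connected, locally finite, and quasi-isometric to $B_4/\langle\Delta^2\rangle$. Let $d$ be its metric and $o$ its base vertex.

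For a vertex $\xi=g\langle\Delta\rangle$ define the linear *height*
$$h_\xi(G)=G(\rho_0(g)e).$$
Call $G$ *centred* if $0<h_o(G)\le h_\xi(G)$ for all neighbours $\xi$ of $o$.

**Proposition 5.** *For all sufficiently small $t>0$:*

(A) *Every centred 9-admissible $G$ is 15-admissible, and $h_\xi(G)\ge4h_o(G)$ whenever $d(o,\xi)=2$.*

(B) *$G^0$ is centred and 9-admissible. For each fixed positive $g$ not divisible by $\Delta$, we have $h_{go}(G^0)\asymp\tau^{-\ell(g)}$ as $t\to0$.*

## 4. Proof of Proposition 5

We rule out a sequence of counterexamples with $t\to0$. All objects may vary along the sequence unless called *fixed*. Asymptotic notation refers to the sequence, and we pass to subsequences freely. Write $G_g=G\circ\rho(g)$.

A sequence of positive braids $g$ is *tame* if, for some fixed $N$, it has at most $N$ syllables and $\|\rho(g)\|\ge t^N$. A sequence of triples is *tame* if it lies in some fixed $\mathcal T_N$, up to positive scalars.

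### 4.1. Leading-order estimates

**Lemma 6.** *Let $M'\ge M_0$ be fixed and let $t\le\vartheta\to0$. Suppose that $G$ is centred and that*
$$G_g(y)\ge-O(\vartheta)|G_g|\quad\text{for every generator $y$ of }\mathcal Q_{M'}\tag{2}$$
*whenever $g$ is simple. Then the following hold.*

(i) *Let $g$ be tame. Write its normal form as $sf\Delta^j$, with $s=s_1$ and $f=s_2\cdots s_m$ (and $s=f=1$ if $m=0$). Then $f$ has boundedly many syllables, and*
$$|G_{sf}|\asymp|G_s|,\qquad |G_g|\gtrsim t\|\rho(g)\|\,|G|.$$
*Moreover, (2) holds for $g$, and $G_g(e)\asymp|G_g|$.*

(ii) *For each fixed braid $g$, we have $G_g(e_k)\ge-O(t)|G_g|$.*

(iii) *Each tame triple is a positive multiple of a triple $\rho(sf)T$, where $s$ is simple, $f$ has boundedly many syllables, $T\in\{T_0,JT_0\}$, and $|G(\rho(sf)T)|\asymp|G_s|$. Its value $(x,y,z)$ under $G$, normalized to have norm one, satisfies*
$$x,y,z\ge-O(\vartheta),\qquad x\le M'(y+z)+O(\vartheta).$$
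*In particular $y+z\asymp1$.*

*Proof.* (i) If $\Delta^{N+1}$ divided $g$, Lemmas 1 and 2 would give $\|\rho(g)\|=O(t^{N+1})$. So $j\le N$, and Lemma 2 bounds the number of syllables of $f$.

We may assume that $s$ is fixed and that $F=G_s/|G_s|$ converges to some $\bar F$. This limit is nonnegative on $\mathcal Q_{M'}$, so $\bar F(e)>0$ by Lemma 4(a). Likewise $G(e)\asymp|G|$. Since $G$ is centred and $\ell(s)\le5$, we get $|G_s|\gtrsim t^{5/6}|G|$.

For $k\in R(s)$ we have $G_s(e_k)=O(t|G|)$, and hence $\bar F(e_k)=0$. Thus $\bar F(e_k)>0$ for some $k\notin R(s)$. Applying Lemma 4(b) successively to $s_2,\dots,s_m$ gives $\bar FA(f)e>0$.

By Lemma 1(d), this number is a combination of finitely many fixed nonnegative numbers, with nonzero coefficients bounded below. It is therefore bounded away from zero. Since $F\rho(f)=FA(f)+O(t)$, we obtain $|G_{sf}|\asymp|G_s|$. The remaining assertions follow from $\|\rho(g)\|\lesssim\tau^{6j}$, the invariance of $\mathcal Q_{M'}$, and Lemma 1(d).

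(ii) The matrix $\rho(\sigma_k^{-1})$ is bounded on the basis vectors other than $e_k$. Hence
$$|G_{g\sigma_k^{-1}}|\lesssim|G_g|+|G_g(e_k)|/t .$$
After multiplication by a power of $\Delta^2$, the fixed braid $g\sigma_k^{-1}$ is tame. So (i) gives
$$G_g(e_k)/(tq^2)\ge-o(1)\big(|G_g|+|G_g(e_k)|/t\big),$$
which implies (ii).

(iii) By symmetry consider $\Theta=\rho(g)T_0\in\mathcal T_N$. Let $E=\sigma_3\sigma_2\sigma_1^2\sigma_2\sigma_3$. By Lemma 1(b), $\rho(E)$ acts as $q^2$ on the span of $u,a,b$, and is $O(t)$ on $c,v,w$. The braid $g'=gE^{N+2}$ is therefore tame, and
$$t^{N+1}|G|\lesssim|G_{g'}|\lesssim|G(\Theta)|+t^{N+2}|G|.$$
It follows that $|G_{g'}|\asymp|G_{g'}(T_0)|$. Since $\rho(g')T_0$ is a positive multiple of $\Theta$, it remains to apply (i) to $g'$. ∎

**Proof of (B).** By Lemma 4(b), $G^0A(s)e>0$ for every simple $s\neq\Delta$. Hence $h_{so}(G^0)\asymp\tau^{-\ell(s)}$, and $G^0$ is centred. Lemma 6 applies with $M'=M_0$ and $\vartheta=t$. Part (i) gives the assertion about heights.

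By (iii), the normalized value of a tame triple satisfies
$$x,y,z\ge-O(t),\qquad x\le M_0(y+z)+O(t),\qquad y+z\asymp1.$$
It lies in $\mathcal C$, because $\tilde y,\tilde z\gtrsim\theta$ and $\Psi(\tilde y,\tilde z)\gtrsim\eta^\kappa\theta^{1-\kappa}\gg t$. ∎

From now on $G$ is centred and 9-admissible. Each of the twelve triples is nonzero and has the form $A(f)T$, where $f$ is fixed, $f$ has at most three syllables, and $T\in\{T_0,JT_0\}$. For simple $s$ we have $\rho(sf)T\in\mathcal T_9$. Therefore:

> (3) For every simple $s$, the values of $G_s/|G_s|$ on the twelve triples lie within $O(t)$ of $\mathcal C$.

So Lemma 6 applies with $M'=M$ and $\vartheta=\eta^\kappa$.

A vertex at distance 2 from $o$ has the form $sfo$, with $sf$ in normal form and $f\ne1$. Its height is
$$\asymp\tau^{-\ell(f)}h_{so}(G)\ge\tau^{-1}h_o(G).$$
This proves the height assertion in (A). It remains to show that $G$ maps every tame triple into $\mathcal C$.

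### 4.2. Propagating the lower bound

Fix a simple $s$ and put $F=G_s/|G_s|$. In this subsection $H$ denotes any sequence $FA(f)$ in which $f$ has boundedly many syllables. Then
$$H(y)\ge-O(\eta^\kappa)\quad\text{for fixed }y\in\mathcal Q_M,\tag{4}$$
$$H(y)\ge-O(t)\quad\text{for fixed }y\in\mathcal A,\tag{5}$$
$$H(qv+\varepsilon b)\ge H(b)/(2M)-O(t),\tag{6}$$
and the mirror image of (6) under $J$ also holds.

Indeed, by Lemma 1(d) it suffices to check these for fixed $f$. Then (4) and (5) follow from Lemma 6(i) and (ii). For (6), consider the tame triple $\rho(sf\sigma_3)JT_0$. Its value under $G/|G_s|$ is $(H(b),0,H(\beta))+O(t)$. Lemma 6(iii) and (5) give $H(b)\le2MH(\beta)+O(t)$.

Define $\delta>0$ by
$$1-\delta=\max\Big\{(1-q\varepsilon)^\kappa,\ \ 1-\frac q{2M},\ \ (1-q\varepsilon)q^{-\kappa}\Big\}.$$
Consider a bounded sequence $(x,y,z)\in\mathbb R^3$ with $y,z\ge-o(\eta)$. Call it

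- *weak* if $x\ge-\Psi(y,z)-o(\eta)$;
- *strong* if $x\ge-(1-\delta)\Psi(y,z)-o(\eta)$.

Changing bounded arguments by at most $r$ changes $\Psi$ by $O(\eta^\kappa r^{1-\kappa}+r)$. Both properties are therefore unaffected by errors $o(\eta)$, and in particular by errors $O(\theta)$ or $O(t)$. By concavity, both are preserved under bounded nonnegative linear combinations.

**Lemma 7.** *The value of $H$ on each of the twelve triples is weak. Its value on each of the following triples, and on their images under $J$, is strong:*

- *a fixed exit;*
- *$W(p)=(1-p)A_2T_0+pT_2$, for $\varepsilon\le p\le1-q\varepsilon$;*
- *$S(p)$, for $\varepsilon\le p\le1$;*
- *$S'$.*

*Proof.* We first show that, for a given $H$, the first assertion implies the second. Exits are strong by (5). Write $H(T_2)=(x_2,y_2,z_2)$, and let $(x,y,z)$ be the value under consideration.

*The triple $W(p)$.* Here $x\ge px_2-O(t)$, $y=y_2$ and $z=pz_2$. Also $\Psi(y_2,pz_2)\ge p^{1-\kappa}\Psi(y_2,z_2)$. Hence
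$$-x\le p^\kappa\Psi(y,z)+o(\eta).$$

*The triple $S(p)$.* In this case let $v,b,c$ also denote their values under $H$, and put $\nu=1-pq\in[\varepsilon,1]$. There is nothing to prove unless $-x\gtrsim\eta$ along a subsequence, so assume this.

Since $x=q(v+p\varepsilon b)$, and both $b$ and $qv+\varepsilon b$ are at least $-O(t)$, we have $b\asymp-v\gtrsim\eta$. Weakness of $H(JT_0)$ gives $b\lesssim\eta^\kappa c^\kappa b^{1-\kappa}$, that is, $b\lesssim\eta c$. Since $c$ is bounded, it follows that
$$b\asymp\eta,\qquad c\asymp1.$$
By (4), $z\ge q\nu c(1-o(1))$. Therefore
$$\Psi(y,z)\ge q\nu\Psi(b,c)-o(\eta).$$
On the other hand, (6) and $b\ge-qv/\varepsilon-O(t)$ give
$$\varepsilon b\ge-qv\Big(1+\frac1{2M\varepsilon}\Big)-O(t).$$
Since $p\ge\varepsilon$, we conclude that
$$-x\le q(-v)\Big(\nu-\frac q{2M}\Big)+O(t)\le\Big(1-\frac q{2M}\Big)\Psi(y,z)+o(\eta).$$

*The triple $S'$.* By (5),
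$$x\ge q(x_2+\varepsilon^2y_2)-O(t),\qquad y\ge qy_2-O(t),\qquad z=q^2z_2,$$
and $qx_2+\varepsilon y_2=H(\gamma)\ge-O(t)$.

Again assume $-x\gtrsim\eta$. As in the previous case, $y_2\asymp-x_2\asymp\eta$ and $z_2\asymp1$. Hence
$$\Psi(y,z)\ge q^{1+\kappa}\Psi(y_2,z_2)-o(\eta),$$
while
$$-x\le q(1-q\varepsilon)(-x_2)+O(t)\le(1-q\varepsilon)q^{-\kappa}\Psi(y,z)+o(\eta).$$

This proves the implication. The first assertion holds for $H=F$ by (3). If it holds for $H$, then it holds for $HA_k$, by the implication and the table in Lemma 3. By induction it holds for every fixed $f$. Lemma 1(d) gives the general case. ∎

Combining Lemmas 6(iii) and 7, we obtain:

> (7) The normalized value of $G$ on any tame triple is weak.

### 4.3. Removing the errors

Take a tame triple and write it as $\rho(sf)T$, as in Lemma 6(iii). Choose a word for $f$ with boundedly many syllables.

If $T=T_0$ and the word ends in $\sigma_1\sigma_2\sigma_3$, delete that ending and replace $T_0$ by $JT_0$. By Lemma 1(b), this only rescales the triple and interchanges its last two entries. Make the mirror-image deletion when $T=JT_0$. After boundedly many deletions, none is possible.

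If at most three syllables remain, the triple belongs to $\mathcal T_9$, and its value lies in $\mathcal C$ by hypothesis. Otherwise, assume by symmetry that $T=T_0$. Lemmas 1(c) and 3 give $A(f)T_0=A(f')Z$ for a prefix $f'$ of $f$, according to the following exhaustive list.

| Ending of $f$ | $Z$ |
|---|---|
| $\sigma_1$, $\sigma_2$, or $\sigma_1\sigma_3^m$ | a combination of exits |
| $\sigma_2\sigma_3^m$, with $m\ge2$ | $W(p_m)$ |
| $\sigma_1\sigma_2^j\sigma_3$, with $j\ge2$ | $S(p_{j-1})$ |
| $\sigma_k\sigma_3^m\sigma_2^j\sigma_3$, with $k\in\{1,2\}$ and $m,j\geq1$ | a combination of exits and $S'$ |

Here "combination" means a bounded nonnegative combination of finitely many fixed triples. Put $H=FA(f')$ and
$$(x,y,z)=F(\rho(f)T_0)=H(Z)+O(t).$$
This triple is strong by Lemma 7, and $y+z\asymp1$ by Lemma 6(iii).

**The lower bound.** Applying (5) to $FA(f)$ shows that $y$, $z$, $qx+\varepsilon y$ and $qx+\varepsilon z$ are all at least $-O(t)$. So $r=\min(\tilde y,\tilde z)$ satisfies
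$$r\gtrsim\theta,\qquad x\ge-O(r).$$

- If $r=o(\eta)$, then $\Psi(\tilde y,\tilde z)/r\asymp(\eta/r)^\kappa\to\infty$.
- If $r\gtrsim\eta$, then $\Psi(\tilde y,\tilde z)\gtrsim\eta$, so the margin $\delta\Psi$ in the strong inequality absorbs its error.

In both cases $x\ge-\Psi(\tilde y,\tilde z)$ eventually.

**The upper bound.** Unless $Z=W(p)$, the triple $Z$ is dominated with constant $M_0$. Then (4) gives
$$x\le M_0(y+z)+o(1)<M(y+z).$$

Suppose $Z=W(p)$. With the notation of Lemma 7,
$$\begin{aligned}
M(y+z)-x&=p\big(M(y_2+z_2)-x_2\big)+(1-p)H(M\alpha-a)+O(t)\\
&\ge(1-p)M_0\,y-O(\eta^\kappa).
\end{aligned}$$
This is positive if $y\ge\eta^{\kappa/2}$.

Otherwise $|y|\le\eta^{\kappa/2}$. Consider the tame triple $\rho(sf\sigma_1^{-1})T_0$. By the action table, its value under $G/|G_s|$ is $(x',y',z')$, where
$$y'=\frac y{tq^2},\qquad z'=x+\frac{\varepsilon y}q,\qquad x'=\frac{z-\varepsilon z'}q .$$
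The numbers $x'$ and $z'$ are bounded, and
$$\eta|y'|=O\big(\eta^{\kappa/2}\log(1/t)\big)\to0.$$
So (7) gives $x'\ge-o(1)$. This means
$$x\le z/\varepsilon+o(1)<M(y+z).$$

Thus $(x,y,z)\in\mathcal C$ eventually, and Proposition 5 is proved. ∎

## 5. From local to global

Now fix a sufficiently small $t>0$.

### 5.1. A locally convex space

For $\xi=go$, let $K_\xi$ be the closed convex cone of all $G$ for which $G_g$ is 9-admissible. This is well defined by (1). Define the closed convex set
$$D_\xi=\{G\in K_\xi:\ 1\le h_\xi(G)\le h_{\xi'}(G)\text{ for all neighbours $\xi'$ of $\xi$}\}.$$
By Proposition 5(A) and (1), every $G\in D_\xi$ satisfies
$$G\in K_{\xi'}\ \text{ if }d(\xi,\xi')\le1,\qquad h_{\xi'}(G)\ge4h_\xi(G)\ \text{ if }d(\xi,\xi')=2.\tag{8}$$

For $G\in D_\xi$, let $\Sigma$ consist of $\xi$ and those neighbours of $\xi$ at which $G$ has the same height. By (8), $G\in D_{\xi'}$ for every $\xi'\in\Sigma$, the vertices of $\Sigma$ are pairwise adjacent, and each of them determines the same set $\Sigma$.

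Let $X$ be the quotient of $\bigsqcup_\xi D_\xi$ obtained by identifying these copies of $G$. We write its points as $(G,\Sigma)$, and define
$$\pi(G,\Sigma)=G,\qquad \mu(G,\Sigma)=h_\xi(G)\quad(\xi\in\Sigma).$$
The group $B_4$ acts on $X$ by $g(G,\Sigma)=(G\rho_0(g)^{-1},g\Sigma)$.

**$X$ is locally convex.** Given $(G,\Sigma)$, choose an open ball $U$ around $G$ on which $h_{\xi'}>h_\xi$ whenever $\xi\in\Sigma$ and $\xi'\notin\Sigma$ is adjacent to a vertex of $\Sigma$. The sets $D_\xi\cap U$, for $\xi\in\Sigma$, together form an open neighbourhood of $(G,\Sigma)$ in $X$.

The map $\pi$ takes this neighbourhood homeomorphically onto the convex set
$$U\cap\bigcap_{\xi\in\Sigma}\big(K_\xi\cap\{h_\xi\ge1\}\big).$$
Indeed, the image lies in this set by (8). Conversely, a point of this set belongs to $D_\xi$ for exactly those $\xi\in\Sigma$ at which its height is least, and these copies are identified.

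On this neighbourhood, $\mu=\min_{\xi\in\Sigma}h_\xi$. Distinct points with the same image under $\pi$ have disjoint sets $\Sigma$. It follows that $X$ is Hausdorff and locally compact.

**$X$ is connected.** By equivariance it suffices to show that $D_o$ meets $D_{\sigma_ko}$ in $X$. Put $G'=G^0\rho_0(\sigma_k)^{-1}$. Both $G^0$ and $G'$ lie in $K_o\cap K_{\sigma_ko}$.

Let $\xi\ne o,\sigma_ko$ be adjacent to one of these two vertices. We use Proposition 5(B).

- If $\xi$ is not of the form $\sigma_lo$, then $h_\xi\ge h_{\sigma_ko}$ at both $G^0$ and $G'$.
- If $\xi=\sigma_lo$, then $h_\xi\ge h_o$ at both points. At $G'$, this holds because the shortest positive representative of $\sigma_k^{-1}\sigma_lo$ has length a positive multiple of 6, while that of $\sigma_k^{-1}o$ has length 5.

Consequently, the point of the segment $[G^0,G']$ at which $h_o=h_{\sigma_ko}$ lies in both cells.

Give $X$ the length metric pulled back by $\pi$ from a Euclidean metric on $V^*$. By local convexity, $\pi$ maps geodesics to straight segments.

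### 5.2. Geodesics

Let $\lambda\mapsto(G(\lambda),\Sigma(\lambda))$ be a geodesic, parametrized by arc length. Each function $\lambda\mapsto h_\xi(G(\lambda))$ is affine. The function $\mu(\lambda)\ge1$ is locally a minimum of affine functions, so it is concave. In particular:

> (9) If $\xi\in\Sigma(\lambda)$ for some $\lambda$, then $h_\xi\ge\mu$ along the entire geodesic.

Put $\lambda_0=0$ and choose $\xi_0\in\Sigma(0)$. Inductively, let $\lambda_{i+1}$ be the first time after $\lambda_i$, if there is one, at which $\Sigma$ contains a vertex $\xi_{i+1}$ at distance at least 2 from $\xi_i$.

For $\lambda'$ near $\lambda$ we have $\Sigma(\lambda')\subset\Sigma(\lambda)$. Hence this first time is well defined, $\lambda_{i+1}>\lambda_i$, and $d(\xi_i,\xi_{i+1})=2$. Write $\phi_i(\lambda)=h_{\xi_i}(G(\lambda))$. By (8),
$$\phi_i(\lambda_i)=\mu(\lambda_i),\qquad \phi_i(\lambda_{i\pm1})\ge4\mu(\lambda_{i\pm1}).\tag{10}$$

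Suppose that the geodesic is defined on $[0,L)$ with $L<\infty$. Then $\mu$ has a finite positive limit at $L$, because it is concave and at least 1. If there were infinitely many $\lambda_i$, the values $\mu(\lambda_i)$ would converge to a positive number. By (10), for large $i$ the affine function $\phi_i$ would be larger at both $\lambda_{i-1}$ and $\lambda_{i+1}$ than at $\lambda_i$. This is impossible.

The geodesic therefore stays in finitely many of the closed cells $D_\xi$, and so it extends to $[0,L]$.

We now use the Hopf–Rinow–Cohn-Vossen theorem [BBI, §2.5]. It says that if every geodesic $[0,L)\to X$ in a connected, locally compact length space extends to $[0,L]$, then the space is complete and any two points are joined by a shortest path.

Thus any two points of $X$ are joined by a geodesic, which $\pi$ maps to a straight segment of the same length. Therefore **$\pi$ is injective and has convex image.**

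### 5.3. Proof of the Theorem

**Faithfulness.** By Proposition 5(B), $(G^0,\{o\})\in X$. If $\rho_0(g)=1$, this point and $(G^0,\{go\})$ have the same image under $\pi$. So $g\in\langle\Delta\rangle$. Since $\rho_0(\Delta)=J$, the kernel of $\rho_0$ is exactly $\langle\Delta^2\rangle$.

If $\rho(g)=1$, taking determinants gives $\ell(g)=0$. Then $g\in\langle\Delta^2\rangle$, and so $g=1$.

**Quasi-isometry and discreteness.** Take a geodesic from $(G^0,\{o\})$ to its translate by $g$, with associated vertices $\xi_0,\dots,\xi_m$. Then $d(\xi_m,go)\le1$, so $d(o,go)\le2m+1$.

By (10), the affine function $\phi_{i+1}-4\phi_i$ is nonnegative at $\lambda_i$ and negative at $\lambda_{i+1}$. It is therefore nonnegative at 0. This gives $h_{\xi_m}(G^0)\ge4^m$, and hence
$$\|\rho_0(g)\|\ge C^{-1}2^{d(o,go)}$$
with $C$ independent of $g$. This proves part 2. Since $\det\rho(g)=\tau^{6\ell(g)}$ takes values in a discrete subgroup of $\mathbb R^\times$, the image of $\rho$ is also discrete.

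**The cone.** We first note that $\rho$ is irreducible for small $t$. The eigenvalue $tq^2$ of $\rho(\sigma_1)$ is simple, with eigenvector $a$ and dual eigenvector $a^*+O(t)$. An invariant subspace either contains the former or is annihilated by the latter. The table shows that $a$ and $a^*$ generate $V$ and $V^*$ under the $A_k$, and this persists for small $t$.

The cone over $\pi(X)$ is convex and invariant. By (9), every $h_\xi$ is positive on it. By irreducibility, it has nonempty interior and its closure contains no line. Its dual cone in $V$ proves part 3. ∎

## 6. Proof of the Corollary

**1.** For the first embedding take $q=\frac12$ and $t=2^{-N}$, with $N$ large.

For the second, let $\omega=(\sqrt5-1)/2$, which is a unit of $\mathbb Z[\omega]$. Take $q=\omega$ and $t=\omega^{6N-4}$, with $N$ large. Then $\tau=\omega^N$, so both $\rho$ and $\rho_0$ take values in
$$GL_6(\mathbb Z[\omega])\subset GL_{12}(\mathbb Z).$$
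Thus both $B_4$ and $B_4/\langle\Delta^2\rangle$ embed in $GL_{12}(\mathbb Z)$.

**2.** Dyer, Formanek and Grossman [DFG] showed that $B_4/\langle\Delta^2\rangle$ is isomorphic to a subgroup of index two in $\mathrm{Aut}(F_2)$. Inducing the representation above gives a faithful integral representation of degree 24.

The same group has finite index in each of the two mapping class groups. It is the stabilizer of a puncture for the five-punctured sphere, and the pure mapping class group for the twice-punctured torus. Induce again.

**3.** We use Salem numbers, as in [Sc]. Let $\chi>1$ be a Salem number and let $\chi'$ be a Galois conjugate of modulus one. It is not a root of unity.

For each $m\ge1$ and all sufficiently large $N$, the Theorem gives faithfulness at $(\chi^{-m},\chi^{-N})$. Galois conjugation gives faithfulness at $(\chi'^{-m},\chi'^{-N})$. These pairs are dense in the torus. ∎

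At the parameters in part 3, none of $q,t,tq,\dots,tq^4$ is a root of unity. Stoimenow's density results [St] therefore apply wherever the representation is irreducible and its invariant Hermitian form is definite. (His $t$ is our $-t$.) At those parameters we obtain faithful representations of $B_4$, with algebraic integer entries, whose images are dense in a conjugate of $U(6)$.
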